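\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rr}{\mathfrak r}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sa}{\mathsf a}
\newcommand{\sw}{\mathsf w}
\newcommand{\sz}{\mathsf z}
\newcommand{\vs}{\varsigma}

\begin{document}
\title[Blow-up for linear perturbations of 2d Euler]{Finite-time blow-up for linear perturbations of the 2d Euler equations with Dini continuous vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
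\maketitle

\begin{abstract}
We consider the planar Euler equations with an added term $Au$, where $A$ is a constant matrix. Friction acting on one component of the velocity is an example. Elgindi and Masmoudi asked whether these equations are globally well-posed. We prove that classical solutions blow up unless the symmetric part of $A$ is a multiple of the identity. There is no external force and no boundary. The initial vorticity is compactly supported, Dini continuous and as small as we like in $L^\infty$, and it becomes unbounded in an arbitrarily short time. We do not obtain H\"older continuous data, for which the question remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem}
Let $A$ be a real $2\times2$ matrix and consider, on $\R^2$,
\begin{equation}\label{E}
\partial_tu+u\cdot\nabla u+\nabla p=Au,\qquad \div u=0 .
\end{equation}
The vorticity $\omega=\curl u$ satisfies
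\begin{equation}\label{V}
\partial_t\omega+u\cdot\nabla\omega=m(D)\omega,\qquad m(\xi)=\frac{\xi^\perp\cdot A\xi^\perp}{|\xi|^2}.
\end{equation}
If the symmetric part of $A$ is $\lambda I$, then $m=\lambda$, and a change of time and amplitude turns \eqref{E} into the Euler equations. Classical solutions are then global when the vorticity is Dini continuous \cite{Ko}, and more generally when $u_0\in B^1_{\infty,1}$ \cite{Vi,HK}. For every other $A$, the operator $m(D)$ is unbounded on $L^\infty$ and the maximum principle is lost. The same loss occurs in viscoelastic models and in resistive magnetohydrodynamics \cite{EM,WZ}.

\subsection{Previous results}
Elgindi and Masmoudi \cite[Section 5]{EM} posed the global well-posedness of \eqref{E} as an open problem. They noted local well-posedness in critical Besov spaces, proved mild ill-posedness in $L^\infty$, and conjectured strong ill-posedness. Elgindi and Shikh Khalil \cite{ESK} proved this conjecture: smooth vorticities which are small in $L^\infty$ can become large quickly. The growth they find is only doubly logarithmic in the scale, and they point out that it is consistent with global regularity. Constantin and Vicol \cite{CV} proved global regularity when a weak dissipation is added.

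\subsection{The main result}
\begin{thm}\label{main}
Suppose that the symmetric part of $A$ is not a multiple of the identity. Let $\beta>1$ and $\ep_0>0$. There is a compactly supported, divergence-free $u_0\in C^1(\R^2)$, smooth away from the origin, such that $\|\omega_0\|_\infty\le\ep_0$ and
\begin{equation}\label{mod}
|\omega_0(x)-\omega_0(y)|\le\frac{C}{L(\log L)^\beta}\qquad\text{for } L=\log\frac1{|x-y|}\ge 2,
\end{equation}
with the following property. For some $T_*\in(0,\ep_0)$, equation \eqref{E} has a solution $u\in C([0,T_*);L^2\cap B^1_{\infty,1})$ with datum $u_0$, and
\[
\limsup_{t\to T_*}\|\omega(t)\|_\infty=\infty .
\]
\end{thm}

The solution is $C^1$ for $t<T_*$, so it is unique among Lipschitz solutions of finite energy. The modulus \eqref{mod} satisfies the Dini condition, with any number of factors $\log L$ to spare. Together with the positive results above, the theorem gives a complete classification.

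\begin{cor}
Every compactly supported datum with Dini continuous vorticity generates a global classical solution of \eqref{E} if and only if the symmetric part of $A$ is a multiple of the identity.
\end{cor}

\begin{rema}
The theorem applies to $A=\operatorname{diag}(-1,0)$, for which energy and enstrophy both decrease. It upgrades the norm inflation conjectured in \cite{EM} to a singularity. It does not settle the problem for smooth or $C^{1,\alpha}$ data.
\end{rema}

\subsection{How the singularity arises}
The solution is a sum of layers at separated scales. Each layer has very small vorticity, but their velocity gradients add up along one particle path. A plane wave changes its amplitude only by a bounded factor, however strongly it is strained. We therefore need a nonlinear way to amplify a layer. It has three parts.

(1) Suppose the layers already present strain the fluid at rate $a$, stretching it by a factor $e^N$ and then undoing the stretch, several times over. We call this a \emph{zigzag}. At a turning point, a wave of amplitude about $e^{-2N}$ produces a shear of order one in Lagrangian coordinates. So we can rearrange a small layer at almost no cost.

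(2) Between two turning points, the effect of $m(D)$ contains a double Hilbert transform with coefficient of order $1/a$. On a corner resolved over $K\simeq N$ dyadic scales, this multiplies the amplitude by $K^2/a$. Two more shears turn the resulting peak into a new corner. With $a=N^{3/2}$, repetition gains any fixed power of $N$.

(3) About $N^{5/2}$ units of amplified amplitude suffice to build a longer and faster zigzag inside the last leg of the old one. The durations are of order $N^{-1/2}$ and are summable.

\subsection{Comparison with recent results}
Building a singularity from nested layers, each evolving in the linearized flow of the previous ones, goes back to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CM,CMZ}. It also underlies the construction for the unforced 3d Euler equations in \cite{OA}, explained in \cite{Zh}. In those works a layer is amplified by vortex stretching, which is absent here. The large effect of a weak wave at its critical time is the Orr mechanism; see \cite{BM}. Large Lagrangian deformations were used at critical regularity by Bourgain and Li \cite{BL}. We also use high-order approximate solutions in the manner of Grenier \cite{Gr}, and Blackwell's approachability argument \cite{Bl}.

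\subsection{Brief outline of the paper}
Section 2 shows how to add one layer to a solution. Section 3 studies zigzags, and Section 4 constructs the amplifier. Section 5 passes from one zigzag to the next. Section 6 proves Theorem \ref{main}.

\section{The building block: adding a layer}

\subsection{Preliminaries and notation}
We write $\xi^\perp=(-\xi_2,\xi_1)$, $\xi\times\zeta=\xi^\perp\cdot\zeta$, $f=\int\hat f(\xi)e^{i\xi\cdot y}d\xi$ and $\|f\|_{\mathbb A}=\|\hat f\|_{L^1}$. We fix an even cutoff $\phi$, nonincreasing on $\R_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
\[
Q_0=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Q_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \Pi(\xi)=\frac{\xi^\perp\otimes\xi}{|\xi|^2}.
\]
After a rotation, the symmetric trace-free part of $A$ is $\alpha_0Q_0+\alpha_1Q_1$ with $|\alpha_0|=|\alpha_1|\ne0$. This persists under rotations by multiples of $\pi/4$. Then
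\begin{equation}\label{m}
m(\cos\psi,\sin\psi)=\tfrac12\operatorname{tr}A-\alpha_0\cos2\psi-\alpha_1\sin2\psi .
\end{equation}

Let $U\in C([0,T];H^\infty)$ solve \eqref{E}, and let $X(t)$ be the particle starting at the origin. The \emph{path} of $U$ is $M(t)=\nabla U(t,X(t))$. Let $\dot F=MF$, with $F(t_0)=I$ at a reference time $t_0$. For a covector $\xi$ put
\[
\xi(t)=F(t)^{-T}\xi,\qquad \mu(t,\xi)=\exp\int_0^tm(\xi(s))\,ds .
\]
Then $\dot\xi=-M^T\xi$, and $\xi(t)\times\zeta(t)$ is constant. The following identities, which compute the angles subtended by a circle and by a line, hold however large $F$ is:
\begin{equation}\label{angle}
\int_{S^1}\frac{d\xi}{|\xi(t)|^2}=2\pi,\qquad \int_\R\frac{|\theta\times\xi|\,ds}{|\xi(t)-s\theta(t)|^2}=\pi\quad(\theta\times\xi\neq0).
\end{equation}

A small-scale perturbation of $U$ near $X(t)$ should solve
\begin{equation}\label{layer}
\partial_tW+(Mx+W)\cdot\nabla W+MW-AW+\nabla P=E,\qquad \div W=0,
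\end{equation}
with $E=0$. Write $W(t,Fy)=Fv(t,y)$ and $g(t,y)=\curl W(t,Fy)$. Then \eqref{layer} with $E=0$ becomes
\begin{equation}\label{lag}
\partial_tg+v\cdot\nabla g=m_t(D)g,\qquad \hat v=\frac{-i\xi^\perp\hat g}{|\xi(t)|^2},\qquad m_t(\xi)=m(\xi(t)),
\end{equation}
and $\nabla W(t,Fy)=F\nabla vF^{-1}=\int\Pi(\xi(t))\hat g e^{i\xi\cdot y}d\xi$. For a unit covector $\theta$ and a profile $h$ on $\R$, the \emph{wave}
\begin{equation}\label{wave}
g=b\,\mu(t,\theta)h'(\theta\cdot y),\qquad v=\frac{b\,\mu(t,\theta)}{|\theta(t)|^2}\,h(\theta\cdot y)\,\theta^\perp
\end{equation}
is an exact solution.

\subsection{The insertion lemma}
\begin{lemm}\label{insert}
There is $C_0=C_0(A)$ such that the following holds for $T\le1/C_0$ and large $\Lambda$. Suppose that on $[0,T]$
\[
\|\nabla U\|_\infty\le\Lambda,\qquad\int_0^T\|\nabla U\|_\infty\,dt\le\log\Lambda,\qquad \|U\|_{H^{104}}\le\rr^{102},\quad \rr\ge1 .
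\]
Let $W$ solve \eqref{layer} with $\|E\|_{L^4}\le\Lambda^{-C_0}$ and $\la x\ra^{-1/3}\nabla P\in L^4$. Assume that
\[
\|\nabla W\|_\infty\le1,\qquad\|W\|_{W^{104,\infty}}+\|\la x\ra^{-1/3}W\|_{L^4}\le\Lambda,
\]
that $W(0)=\nabla^\perp\Psi$ with $\Psi$ smooth and $|\Psi|\le\Lambda$, and that $\|\curl W(0)\|_\infty\le\Lambda^{-C_0T}(\log\Lambda)^{-2}$. Then \eqref{E} has a solution $U'\in C([0,T];H^\infty)$ with these properties.
\begin{enumerate}
\item Its path is $M'=M+\nabla W(t,x(t))+O(\Lambda^{-10})$, where $\dot x=Mx+W(t,x)$ and $x(0)=0$.
\item $\|\nabla U'(t)\|_\infty\le\max\{\|\nabla U(t)\|_\infty+\Lambda^{-10},\ |M(t)|+2\}$.
\item $\|U'-U\|_{L^2\cap L^\infty}\le\Lambda^{-10}/\rr$ and $\|U'\|_{H^{104}}\le(\Lambda^{C_0}\rr)^{102}$.
\item $U'(0)-U(0)$ is supported in $|x|\le\Lambda^{-20}/\rr$. Its curl equals $\curl W(0,0)$ at the origin and is bounded by $\|\curl W(0)\|_\infty+\Lambda^{-10}$.
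\end{enumerate}
\end{lemm}

We call the passage from $U$ to $U'$ \emph{adding a layer}.

\begin{proof}
Take $Y=\Lambda^{C'}$ and $\ell=Y^{-C''}/\rr$, where $1\ll C'\ll C''\ll C_0$. Write $U'=U+\ell w(t,(x-X)/\ell)$ with $w(0)=\nabla^\perp(\phi(|x|/Y)\Psi)$. With $U^\ell=\ell^{-1}(U(t,X+\ell x)-U(t,X))$, we have
\[
\partial_tw+(U^\ell+w)\cdot\nabla w+w\cdot\nabla U^\ell+\nabla p=Aw .
\]
By the Gagliardo--Nirenberg inequality, $\|\nabla^{k+1}U^\ell\|_\infty\le C\Lambda(\ell\rr)^k$ for $1\le k\le101$.

\emph{Step 1: Existence.} While $\|\nabla w\|_\infty\le1$, the energy estimate gives $\|w\|_{H^{100}}\le\Lambda^CY$. Let $r=\log Y$. Singular integrals have norm at most $Cr$ on $L^r$, and the source $w\cdot\nabla\curl U^\ell$ in the vorticity equation is at most $Y^{-1}$ in $L^r$. Hence
\[
\|\nabla w\|_{L^r}\le Cre^{CrT}\big(\|\curl W(0)\|_\infty+\Lambda/Y\big).
\]
Averaging over balls of radius $Y^{-3}$ gives $\|\nabla w\|_\infty\le C\|\nabla w\|_{L^r}+Y^{-1}\le1/2$. So $w$ exists on $[0,T]$. Statements (3) and (4) follow by scaling and by the $H^{104}$ energy estimate for $U'$.

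\emph{Step 2: A weighted estimate.} Suppose $\partial_tz+B\cdot\nabla z+\nabla p=G$ with $\div z=\div B=0$, so that $\nabla p=\nabla\Delta^{-1}\div(G-z\cdot\nabla B)$. Let $\varrho=\la x-x_B(t)\ra^\lambda$, where $x_B$ is a trajectory of $B$ and $-\frac12<\lambda<\frac32$. Since $\varrho^4$ is an $A_4$ weight \cite[Chapter V]{St},
\begin{equation}\label{weight}
\tfrac d{dt}\|\varrho z\|_{L^4}\le C\|\nabla B\|_\infty\|\varrho z\|_{L^4}+C\|\varrho G\|_{L^4}.
\end{equation}
With $z=w$ and $\lambda=1$ this gives $\|\la x\ra w\|_{L^4}\le Y^C$. Interpolating with the $H^{100}$ bound, we get $\|\la x\ra^{4/5}\nabla w\|_{L^4\cap L^\infty}\le Y^C$. Thus $|\nabla w|\le\Lambda^{-10}$ outside a ball of radius $Y^C$. Inside that ball, $|\nabla U^\ell-M|\le1$. This proves (2).

\emph{Step 3: Comparison.} The difference $z=w-W$ solves the equation of Step 2 with $B=Mx+W$ and
\[
G=(A-M)z-z\cdot\nabla w-E-(U^\ell-Mx)\cdot\nabla w-(\nabla U^\ell-M)w .
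\]
Take $\lambda=-2/5$. The formula for the pressure is valid because this weighted space contains no nonzero harmonic function. Since $|U^\ell-Mx|\le C\Lambda(\ell\rr)^{1/5}|x|^{6/5}$, and similarly for the gradient, the last three terms of $G$ have weighted norm at most $\Lambda^C/Y$. Also $\|\varrho z(0)\|_{L^4}\le C\Lambda Y^{-1/15}$ and $|x(t)|\le\Lambda^C$. So \eqref{weight} gives $\|\varrho z\|_{L^4}\le\Lambda^CY^{-1/15}$. Interpolation with the $H^{100}$ bound gives $|z|+|\nabla z|\le\Lambda^CY^{-1/30}$ on the unit ball around $x(t)$. By Gronwall's lemma, the trajectory of $U^\ell+w$ from the origin stays within $\Lambda^CY^{-1/30}$ of $x(t)$. This proves (1).
\end{proof}

\subsection{Parameters}
Fix an even integer $J\ge4\beta+20$. We then choose $\kappa$ small, $\ep\ll\kappa$, and $N$ large, in this order. Set
\[
a=N^{3/2},\quad\tau=N/a,\quad K=\kappa N,\quad\delta=e^{-N/10},\quad\Lambda=e^{N/\ep^4},\quad\gamma=N^{(J-2)/4}.
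\]
The constants $C,c$ depend on $A$ and $J$, while $C_\ep,c_\ep$ may also depend on $\kappa$ and $\ep$. In Sections 3--5 we assume
\begin{equation}\label{stand}
T\le\ep^5,\qquad\|\nabla U\|_\infty\le\Lambda,\qquad\int_0^T\|\nabla U\|_\infty\,dt\le N/\ep^3 .
\end{equation}
This is verified in Section 6. Every layer will have initial vorticity at most $C_\ep\delta$, which is small enough for Lemma \ref{insert}. Since $\|F\|\le\Lambda^\ep$, the errors $O(\Lambda^{-10})$ are negligible even after conjugation by $F$, and we do not display them.

\section{Zigzags}

Take times $0<t_0<\dots<t_{J+1}$ with $t_1-t_0=\tau$, $t_{i+1}-t_i=2\tau$ for $1\le i<J$, and $t_{J+1}-t_J=(1+\kappa)\tau$. The intervals $[t_{i-1},t_i]$ are the \emph{legs}, and $t_1,\dots,t_J$ are the \emph{joints}. Let $\mathsf p(t)$ be the continuous function which vanishes on $[0,t_0]$ and at the joints, equals $(-1)^{i+1}$ on the $i$-th leg, and equals $1$ after $t_{J+1}$, apart from affine ramps of length $\ep/a$ next to $t_0,\dots,t_J$.

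\begin{defn}\label{zig}
A path is an \emph{$N$-zigzag} if $\int_0^{t_0}|M|\,dt\le\ep N$ and $|M-a\mathsf pQ_0|\le\ep a$ on $[t_0,t_{J+1}]$.
\end{defn}

\subsection{The geometry of a joint}
Let $e^i=e_1$ for odd $i$ and $e^i=e_2$ for even $i$. Define $\xi_i$ by $\xi_i(t_i)=e^i$, and put $\theta_i=\xi_i/|\xi_i|$. In particular $\xi_0=e_2$.

At a joint $t_i$, a covector parallel to $e^{i+1}+\vs e^i$ is said to have \emph{slope} $\vs$. Let $z_\pm$ be the multiple of $\xi_{i\pm1}$ with $z_\pm(t_i)=e^{i+1}+\vs_\pm e^i$. Let $z(t)$ be $z_-(t)$ on the leg before $t_i$ and $z_+(t)$ on the leg after it. The \emph{misalignment} of the joint is $\eta_i=\vs_+-\vs_-$.

\begin{lemm}\label{joint}
For an $N$-zigzag the following hold.
\begin{enumerate}
\item On the legs next to $t_i$, the direction of $\xi_i(t)$ is $e^i+O(\ep)$. Outside the ramps, $\log|\xi_i(t)|$ increases away from $t_i$ at rate $a(1+O(\ep))$. In particular $|z(t)||\xi_i(t)|\simeq1$.
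\item The derivative of $\eta_i$ with respect to the path is
\[
D\eta_i[\Delta]=\pm\int z\cdot\Delta z^\perp\,dt .
\]
It is bounded by $C\|\Delta\|_\infty/a$ and is locally Lipschitz in $M\in L^\infty$, with constant at most $C$.
\item If $\zeta(t_i)=e^{i+1}+\vs e^i$, then $|\zeta(t)|\simeq|z(t)|+|\vs-\vs_\pm|/|z(t)|$ on the two legs. If $|b(t)|\le1$, then
\[
|D\eta_i[b\,\Pi(\zeta(t))]|\le C(|\vs-\vs_-|+|\vs-\vs_+|)/a .
\]
\item If instead $z_\pm$ is defined by being parallel to $e^{i+1}$ at time $t_i\pm d$, where $1/a\le d\le\tau$, then the same statements hold on $[t_i-d,t_i+d]$, and $\eta_i$ changes by $O(e^{-ad})$.
\end{enumerate}
\end{lemm}

\begin{proof}
On a leg, the slope of a covector relative to the expanding axis satisfies a Riccati equation $\dot\vs=-2a|\mathsf p|\vs+O(\ep a(1+\vs^2))$. The same is true backward in time, with the axes exchanged. So slopes starting at $0$ remain $O(\ep)$, and two bounded slopes approach each other at rate $2a(1+O(\ep))$ outside the ramps. This gives (1), (4) and the Lipschitz bound in (2).

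If $z'$ is the variation of $z$, then $\frac d{dt}(z\times z')=-z\cdot\Delta z^\perp$. Integrating over both legs gives (2).

For (3), write $\zeta=z_\pm+q\xi_i$ with $q=\vs-\vs_\pm$. The two terms are nearly orthogonal. Moreover
\[
|z\cdot\Pi(\zeta)z^\perp|=q^2/|\zeta|^2\le Cq^2/(|z|^2+q^2|z|^{-2}),
\]
and the integral of the right side is at most $C|q|/a$.
\end{proof}

\subsection{Stars}
Let $\theta_i^*$ be the unit vector at angle $(i-1)\pi/(4J)$. A zigzag is a \emph{star} if $|\theta_i\times\theta_i^*|\le1/(100J)$ for $1\le i\le J+1$. For $i=1$ this is automatic.

In a star the directions $\theta_0,\dots,\theta_{J+1}$ are pairwise transversal. Lemma \ref{joint} gives $\log|\xi_{i-1}\times\xi_i|=a(t_i-t_{i-1})+O(\ep N)$. Therefore
\begin{equation}\label{size}
\log|\xi_i|=N+O(\ep N)\quad(1\le i\le J),\qquad\log|\xi_{J+1}|=K+O(\ep N).
\end{equation}
On the $k$-th leg one of $|\theta_{k-1}(t)|$, $|\theta_k(t)|$ is at most $C$, and on the first leg $|\theta_1(t)|\le C$. Since $|\theta_i(t)||\theta_k(t)|\ge|\theta_i\times\theta_k|$,
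\begin{equation}\label{avoid}
|\theta_i(t)|\ge c\quad\text{for }t\in[t_0,t_{J+1}]\setminus[t_{i-1},t_{i+1}].
\end{equation}
Finally, if a unit covector $\theta$ is transversal to $\theta_i$, its slope $\vs$ at $t_i$ satisfies
\begin{equation}\label{cross}
|\vs-\vs_-|=\frac{|\xi_{i-1}\times\theta|}{|\xi_{i-1}\times\xi_i|\,|\xi_i\times\theta|}\le C|\xi_i|^{-2}\le e^{-N}.
\end{equation}
Up to time $t_i$, these facts use only the transversality of $\theta_0,\dots,\theta_i$.

\begin{lemm}\label{steer}
Suppose $M$ is an $N$-zigzag with $\max|\eta_i|\le\eta$, where $e^{-N}\le\eta\le N^{-J}$. Adding at most $J+Ca\eta/\delta$ layers changes $M$ by $O(a\eta)$ and turns it into a star. The initial vorticities of these layers, and the partial sums of their values at the origin, are $O(\min\{\delta,a\eta\})$.
\end{lemm}

Here the tolerance in Definition \ref{zig} may increase by $O(\eta)$. We will always have room for this.

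\begin{proof}
We use waves \eqref{wave} with a fixed compactly supported profile such that $h(0)=0$ and $h'(0)=1$. Such a wave adds $b\mu(t,\theta)\Pi(\theta(t))$ to $M$. It replaces $F$ by $F(I+s(t)\theta^\perp\otimes\theta)$, where $s(t)=b\int_{t_0}^t\mu|\theta(t')|^{-2}dt'$. Hence it replaces $\xi_k$ by
\begin{equation}\label{shift}
\xi_k+s(t_k)(\theta\times\xi_k)\theta .
\end{equation}

We treat the joints in increasing order. Suppose $\theta_1,\dots,\theta_i$ are in place. By \eqref{avoid} and \eqref{shift}, a wave with $\theta=\theta_i$ or $\theta=e_2$ moves each of them by $O(|b|)$. It changes the later misalignments by $O(|b|/a)$.

While $|\eta_i|>C\delta/a$, add a wave along $\theta_i$ with $b=\pm\delta$, followed by a wave along $e_2$ with the opposite amplitude. By Lemma \ref{joint}(2), the first changes $\eta_i$ by an amount comparable to $\delta/a$, with the sign of our choice. By Lemma \ref{joint}(3) and \eqref{cross}, the second changes it by $o(\delta/a)$. After at most $Ca\eta/\delta$ such pairs, $|\eta_i|\le C\min\{\delta/a,\eta\}$.

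Now add one more wave along $\theta_i$. By \eqref{shift}, it replaces $z_+$ by $z_+\pm s(t_{i+1})|\xi_i|^{-2}\xi_i$, and $s(t_{i+1})|\xi_i|^{-2}\simeq b/a$. By \eqref{cross}, the result is parallel to $\theta_{i+1}^*$ for some $|b|\le Ca(|\eta_i|+e^{-N})$. Over the $J$ joints, the bound $\eta$ is multiplied by at most a constant.
\end{proof}

\section{The amplifier}

Let $\bar t=t_J+\tau/2$. Fix a finite family of smooth real densities of mean zero on the circle of directions. The family may depend on $\ep$. Given such a density and a time $t_*$, let $\nu$ be the signed measure on directions $\xi$ under which the direction of $\xi(t_*)$ has that density. The associated \emph{response} is
\begin{equation}\label{R}
R(t)=\mathbf 1_{t>\bar t}\int\frac{\mu(t,\xi)}{\mu(\bar t,\xi)}\,\Pi(\xi(t))\,d\nu(\xi).
\end{equation}
We will work under the hypothesis
\begin{equation}\label{H}
\begin{gathered}
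M\text{ is a star},\qquad|M|\le2a/\ep^3,\qquad\|F(t_*)\|\le e^{10K},\\
|\theta_i(t)|\ge1\quad\text{for }t\ge t_{J+1},\ 1\le i\le J .
\end{gathered}
\end{equation}

\begin{prop}\label{supply}
Let $\sigma=c_\ep\gamma\delta$. Starting from a star $M_0$, one can construct solutions with paths $M_1,M_2,\dots$ as follows. At step $k$ we choose any time $t_*$ and any density for which $M_k$ satisfies \eqref{H}, and we let $R_k$ be the response computed along $M_k$. As long as $n\sigma\le N^3$,
\begin{equation}\label{sum}
\Big\|M_n-M_0-\sigma\sum_{k<n}R_k\Big\|_\infty\le e^{-K/3},
\end{equation}
and $M_n$ is a star provided it is still an $N$-zigzag. Each step adds at most $J+1$ layers. Their initial vorticities are at most $C_\ep\delta$, and at most $\delta^3$ at the origin.

If $M_0$ is not a star, the estimate \eqref{sum} still holds with $\sigma=\delta$ and $\bar t=t_0=0$, assuming only the bounds on $|M|$ and $\|F(t_*)\|$. In this case the initial vorticities vanish at the origin.
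\end{prop}

The point is the factor $\gamma$: a layer of initial size $\delta$ acts, on average, like one of size $\gamma\delta$.

\subsection{A cell}
Let $\Gamma=e^{C_1K}$, where $C_1$ is fixed in Section 4.3. We choose $\kappa$ so small that every power $\Gamma^C$ below is at most $\delta^{-1/10}$. A \emph{profile} is a smooth real function $h$ with
\[
h(0)=h'(0)=h''(0)=0,\qquad\|h^{(l)}\|_{L^1\cap L^\infty}\le C_l\Gamma^{l+1}\quad(l\ge0),
\]
where the $C_l$ do not depend on $N$.

Given profiles $h=(h_1,\dots,h_J)$, let $g_i$ and $v_i=\dot s_i(t)h_i(\theta_i\cdot y)\theta_i^\perp$ be the wave \eqref{wave} along $\theta_i$. We choose its amplitude $b_i$ so that $\int_{I_i}\dot s_i\,dt=1$, where $I_i=[t_i-\tau/2,t_i+\tau/2]$. By \eqref{size}, \eqref{avoid}, \eqref{H} and the bound $\|F\|\le e^{\ep N}$ before $t_0$,
\begin{equation}\label{kick}
b_i\simeq a|\xi_i|^{-2}\le e^{-3N/2},\qquad0<\dot s_i\le Ca,\qquad\dot s_i\le e^{-N/2}\ \text{ off }I_i .
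\end{equation}

Fix $\hat f_0$ smooth, real, even and of integral zero. We require that it is the sum of a nonzero nonnegative part supported within $1/10$ of $\pm e_2$ and a part supported in a compact subset of $0<|\xi|<1/100$. Write $\vartheta_i$ for the covector $\theta_i^\perp$. Let $\tilde m_t$ be the constant $m(\vartheta_i(t))$ for $t\in I_i$, and let $\tilde m_t=m_t$ otherwise. Define
\begin{equation}\label{fh}
\begin{gathered}
\partial_tf_h+\sum_i\mathbf 1_{I_i}v_i\cdot\nabla f_h=\tilde m_t(D)f_h,\qquad f_h(0)=f_0,\\
R_h(t)=\int\Pi(\xi(t))\hat f_h(t,\xi)\,d\xi .
\end{gathered}
\end{equation}

\begin{lemm}\label{cell}
Assume \eqref{H}. For each $h$ and each sign, one can add a layer such that
\[
M'=M\pm\delta R_h+O(\delta^2\Gamma^C),\qquad|F^{-1}(M'-M)F|\le\delta\Gamma^C .
\]
Its initial vorticity is at most $C\delta$ and vanishes at the origin. Moreover $|R_h|+|\dot R_h|\le\Gamma^C$.
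\end{lemm}

\begin{proof}
We seek a solution of \eqref{lag} of the form $g=\sum g_i+f$ with $f(0)=\pm\delta f_0$. Write $v[f]$ for the velocity of $f$. The equation is $\mathcal Lf=\mathcal N(f)$, where
\begin{align*}
\mathcal Lf&=\partial_tf+\sum_i\mathbf 1_{I_i}v_i\cdot\nabla f-m_t(D)f,\\
-\mathcal N(f)&=v[f]\cdot\nabla f+\sum_iv[f]\cdot\nabla g_i+\sum_i\mathbf 1_{I_i^c}v_i\cdot\nabla f+\sum_{i\ne j}v_i\cdot\nabla g_j .
\end{align*}

\emph{Step 1: The norms.} Before $I_1$, put $\la\xi\ra_t=1+|\xi|/\Gamma$. From the beginning of $I_i$ until the beginning of $I_{i+1}$, or until $T$ if $i=J$, put
\[
\la\xi\ra_t=1+\Gamma^{1-2i}|\xi'|+\Gamma^{-1-2i}|\xi''|,\qquad\xi'=\theta_i^\perp\cdot\xi,\quad\xi''=\theta_i\cdot\xi .
\]
These weights are submultiplicative and, up to constants, decrease in time. They satisfy $|\xi|\le\Gamma^C\la\xi\ra_t$ and $\la\xi\ra_t\le C(1+|\xi|/\Gamma)$. Let $\|f\|_k=\sup_{t,\xi}\la\xi\ra_t^k|\hat f(t,\xi)|$. In what follows it is important that the exponents of $\Gamma$ do not depend on $k$.

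\emph{Step 2: The linear equation.} We claim that if $\mathcal Lf=r$, then
\begin{equation}\label{lin}
\|f\|_k\le C_k\Gamma^C\big(\|f(0)\|_{k+2J}+\|r\|_{k+2J}\big).
\end{equation}
Off the intervals $I_i$ the evolution is a bounded multiplier. On $I_i$, fix $\xi'$ and let $\varphi$ be the partial Fourier transform of $f$, a function of $\theta_i\cdot y$. It solves
\[
\partial_t\varphi+i\xi'\dot s_ih_i\varphi=m_t(\xi',D)\varphi+r .
\]
Put $\lambda=\Gamma^2(|\xi'|+\Gamma^{2i-1})$. Then $|\xi'|\|h_i^{(l)}\|_\infty\le C_l\lambda^l$ for $l\ge1$. Since $h_i$ is real, the energy $\mathcal E(\varphi)=\sum_{l\le k}\lambda^{-l}\|\varphi^{(l)}\|_{L^2}$ satisfies $\dot{\mathcal E}\le C_k(1+\dot s_i)\mathcal E+\mathcal E(r)$.

We have $\int_{I_i}\dot s_i=1$ and $\la\xi\ra_t=(1+\Gamma^{1-2i}|\xi'|)(1+|\xi''|/\lambda)$. So the norm $\|\la\xi\ra_t^k\hat f\|_{L^2(d\xi'')}$ is propagated up to a factor $C_k$, uniformly in $\xi'$. This norm is at most $C\Gamma^C\|f\|_{k+1}$. To return to the supremum, use Duhamel's formula with the source $\xi'\dot s_i\hat h_i*\hat f$ and apply the Cauchy--Schwarz inequality in $\xi''$. We lose two derivatives and a factor $C_k\Gamma^C$ on each $I_i$, which proves \eqref{lin}. The same proof applies to \eqref{fh}.

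\emph{Step 3: The nonlinear terms.} By the first identity in \eqref{angle}, polar coordinates give $\int\la\xi\ra_t^k|\widehat{v[f]}|\,d\xi\le C\Gamma^C\|f\|_{k+2}$. Hence
\[
\|v[f]\cdot\nabla f'\|_k\le C_k\Gamma^C\|f\|_{k+2}\|f'\|_{k+1}.
\]
The Fourier transform of $v[f]\cdot\nabla g_i$ is bounded by
\[
Cb_i\int\frac{|\theta_i\times\xi|}{|\xi(t)-s\theta_i(t)|^2}\,|\hat f(\xi-s\theta_i)|\,|\widehat{h_i''}(s)|\,ds .
\]
So the second identity in \eqref{angle} gives $\|v[f]\cdot\nabla g_i\|_k\le C_kb_i\Gamma^C\|f\|_k$. By \eqref{kick}, the third term of $\mathcal N$ is at most $C_ke^{-N/2}\Gamma^C\|f\|_{k+1}$. Each summand of the fourth term is a product of functions of two transversal variables, and has norm at most $C_kae^{-3N/2}\Gamma^C$.

Define $\mathcal Lf^{0}=0$ and $\mathcal Lf^{n+1}=\mathcal N(f^n)$, all with datum $\pm\delta f_0$. By induction on $n$, for every $k$,
\[
\|f^0\|_k\le C_k\delta\Gamma^C,\qquad\|f^{n+1}-f^n\|_k\le C_{n,k}(\delta\Gamma^C)^{n+2}.
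\]
The residual $\mathcal N(f^{n-1})-\mathcal N(f^n)$ is at most $C_{n,k}(\delta\Gamma^C)^{n+1}$. Let $W$ be the velocity of $\sum g_i+f^n$ in the original variables, and let $E$ be the velocity of the residual. Since $|\xi|^{-1}\in L^{4/3}_{\rm loc}$, the Hausdorff--Young inequality gives $\|E\|_{L^4}\le\Lambda\delta^{n/2}$. We fix $n=n(\ep)$ so that this is at most $\Lambda^{-C_0}$. The other hypotheses of Lemma \ref{insert} follow from $\|\nabla W\|_\infty\le\delta\Gamma^C$, $\|F\|\le\Lambda^\ep$, and the fact that $\la x\ra^{-4/3}$ is integrable along a line.

\emph{Step 4: The new path.} Let $\dot y=v(t,y)$ and $y(0)=0$. The profiles vanish to third order at $0$, and $|v[f^n]|+|\nabla v[f^n]|\le\delta\Gamma^C$. Hence $|y(t)|\le\delta\Gamma^C$ and $|\nabla v(t,y(t))|\le\delta\Gamma^C$. This is the bound on $F^{-1}(M'-M)F$. Also
\[
M'-M=\int\Pi(\xi(t))\hat f^0\,d\xi+O(\delta^2\Gamma^C).
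\]

It remains to replace $f^0$ by $\pm\delta f_h$. On $I_i$ we have $|\theta_i(t)|^2\le e^{-N/2}$, and $|\xi(t)|\ge|\theta_i\times\xi|/|\theta_i(t)|$. Therefore
\begin{equation}\label{align}
|\sin\angle(\xi(t),\vartheta_i(t))|\le e^{-N/2}|\xi|/|\theta_i\times\xi|\qquad(t\in I_i).
\end{equation}
It follows that $\|(m_t-\tilde m_t)\hat f^0\|_{L^2}\le\delta e^{-N/4}\Gamma^C$. The $L^2$ estimate gives the same bound for $f^0\mp\delta f_h$. Splitting the frequencies at $|\xi|=e^{N/8}$ and using \eqref{lin}, we get $\|f^0\mp\delta f_h\|_{\mathbb A}\le\delta e^{-N/8}\Gamma^C$. The bounds on $R_h$ follow from \eqref{lin}, \eqref{fh} and $|\partial_t\Pi(\xi(t))|\le C|M|$.
\end{proof}

\subsection{Averages of shears}
For a unit covector $\theta$, let $T_hf(y)=f(y-h(\theta\cdot y)\theta^\perp)$. Shears preserve measure, but their signed averages can multiply by an arbitrary bounded function.

\begin{lemm}\label{avg}
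Let $B\ge2$ and $0<\rho<1$. Let $\chi$ be a complex function with $\chi(0)=0$, $|\chi|\le C_\ep$ and $\|\chi^{(l)}\|_{L^1\cap L^\infty}\le C_lB^{l+1}$. Let $q(s)=\int e^{-isL}\check q(L)\,dL$ with $q(0)=0$, $\int|\check q|\le C$ and $\int|L\check q|\le B$. If $\Gamma\ge(B/\rho)^2$, there is a complex measure $\mathsf m$ on profiles, of mass zero and total variation at most $C_\ep$, such that
\[
\Big\|\int T_h\,d\mathsf m(h)-\chi(\theta\cdot y)\,q(\theta^\perp\cdot D)\Big\|_{\mathbb A\to\mathbb A}\le C_\ep\rho^{1/4}B^C .
\]
\end{lemm}

\begin{proof}
We may assume that $\chi$ is real and $|\chi|\le1$. Let $\Theta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $0\le u\le1$ and $|L|\le B/\rho$, the function $h=L\Theta((\chi-u)/\rho)$ is a profile. On $e^{i\xi\cdot y}$, the operator $T_h$ is multiplication by $e^{-i\xi'h(\theta\cdot y)}$, where $\xi'=\theta^\perp\cdot\xi$. Now
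\[
\int_0^1(e^{-i\xi'h}-1)\,du=\int_0^{\chi_+}\big(e^{-i\xi'L\Theta(s/\rho)}-1\big)ds=(e^{-i\xi'L}-1)\chi_++\mathcal E(\chi).
\]
Here $\mathcal E$ is $2$-Lipschitz, $\mathcal E(0)=0$ and $|\mathcal E|\le2\rho$. Hence
\[
\|\mathcal E(\chi)\|_{\mathbb A}\le C\|\mathcal E(\chi)\|_{L^2}^{1/2}\|\chi'\|_{L^2}^{1/2}\le C\rho^{1/4}B^C,
\]
uniformly in $\xi'$ and $L$. Subtract the same identity for $-\chi$, and integrate against $\check q(L)\,dL$ over $|L|\le B/\rho$. The omitted values of $L$ contribute $O(\rho\|\chi\|_{\mathbb A})$.
\end{proof}

\subsection{The gain}
\begin{lemm}\label{gain}
Assume \eqref{H}. There is a probability measure on the choices of sign and $h$ under which the mean of $\pm R_h$ is $c_\ep\gamma\,(R+O(e^{-K/2}))$, uniformly in time.
\end{lemm}

\begin{proof}
For $1\le i<J$, let $\mu_i(\xi)$ be the exponential of $\int m(\xi(t))dt$ over the gap between $I_i$ and $I_{i+1}$. Define $\mu_0$ in the same way on $[0,t_1-\tau/2]$. Up to a factor comparable to $1$ and independent of $h$,
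\begin{equation}\label{chain}
f_h(\bar t)=T_{h_J}\mu_{J-1}(D)T_{h_{J-1}}\cdots\mu_1(D)T_{h_1}\mu_0(D)f_0 .
\end{equation}

\emph{Step 1: The multipliers.} Write $\mu_i(s)=\mu_i(\theta_i+s\theta_{i+1})$, and split it into even and odd parts, $\mu_i(s)=\mu_i^+(|s|)+\operatorname{sgn}(s)\mu_i^-(|s|)$. We claim that for $|\log|s||\le N/2$,
\begin{equation}\label{parity}
|s\mu_i'(s)|\le C/a,\qquad\mu_i^+\simeq1,\qquad|\mu_i^-|\simeq1/a,
\end{equation}
and that $\mu_i^-$ has constant sign.

Let $r(t)=|s||\theta_{i+1}(t)|/|\theta_i(t)|$. Across the gap, $\log r$ decreases at rate $2a(1+O(\ep))$ from above $N/4$ to below $-N/4$. The two covectors point within $O(\ep)$ of the two axes. So \eqref{m} gives
\[
m(\theta_i(t)+|s|\theta_{i+1}(t))-m(\theta_i(t)-|s|\theta_{i+1}(t))=(-4\alpha_1+O(\ep))\frac r{1+r^2}.
\]
The logarithmic derivative in $s$ of each term is $O(r/(1+r^2))$. Integration in time proves the claim.

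\emph{Step 2: The choice of measures.} For $1\le i\le J-2$, take
\[
\hat\chi_i(\zeta)=\zeta^{-1}\big(\phi(e^{-(2i+1)K}\zeta)-\phi(e^{-2iK}\zeta)\big).
\]
Then $\chi_i$ is odd and bounded by an absolute constant. The function $\hat\chi_i$ is nonnegative on $\R_+$, where it has integral $K$.

Let $\Omega=e^{C_3K}$ with $C_3$ large, and let $\hat\chi_{J-1}=\phi(\cdot-\Omega)-\phi(\cdot+\Omega)$.

Parametrize directions by $\theta_{J-1}+s\theta_J$. Since $\|F(t_*)\|\le e^{10K}$, the measure $\nu$ has a density $n(s)$ with $|n|+|n'|\le e^{CK}/(1+s^2)$. Changing $\nu$ by $e^{-K}$ in total variation, we may assume that $n$ is supported in $|s|\le e^{CK}$ and still has integral zero. Let $\hat\chi_J=\Omega^{-1}n(\cdot/\Omega)$. Then $\chi_J(0)=0$ and $|\chi_J|\le C_\ep$.

For $i<J$, let $q_i(s)=\phi(s/\Omega^2)-\phi(10s)$. Let $q_J(s)=\phi(10(s/s_0-1))$, where $s_0=\Omega\,\theta_J^\perp\cdot\theta_{J-1}$.

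Lemma \ref{avg} applies to all these pairs with some $B=e^{C_2K}$. We take $\rho$ to be a large negative power of $B$ and $\Gamma=(B/\rho)^2$, which fixes $C_1$. Integrate \eqref{chain} against the product of the resulting measures. Each $T_{h_i}$ is replaced by $\chi_i(\theta_i\cdot y)q_i(\theta_i^\perp\cdot D)$, with a total error $O(e^{-K})$ in $\mathbb A$.

\emph{Step 3: The averaged function.} After $i$ factors, the frequency is $\xi^{(i)}=\xi^{(0)}+\sum_{l\le i}\zeta_l\theta_l$, where $\zeta_l$ is the variable of $\hat\chi_l$. The filter $q_1$ keeps exactly the nonnegative part of $\hat f_0$. The filters $q_2,\dots,q_{J-1}$ equal $1$ on the frequencies present, and $q_J$ keeps exactly the packet $\zeta_{J-1}\approx+\Omega$.

Put $\zeta_0=\theta_1^\perp\cdot\xi^{(0)}$. For $1\le i<J$, $|\zeta_i|\ge ce^K|\zeta_{i-1}|$. Hence \eqref{parity} gives $\mu_i(\xi^{(i)})=\mu_i(c_i\zeta_{i-1}/\zeta_i)+O(e^{-K})$, with constants $|c_i|\simeq1$.

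For fixed $\xi^{(J-1)}=\Omega\theta_{J-1}+O(e^{2JK})$, the direction of $\xi^{(J)}$ is distributed according to $\nu$, up to $O(e^{-K})$ in total variation, if $C_3$ is large. So the angular distribution of the averaged Fourier transform is $\mathcal G\nu+O(C_\ep K^Je^{-K})$, where
\[
\mathcal G=\int\prod_{i=1}^{J-1}\mu_i(c_i\zeta_{i-1}/\zeta_i)\ d\lambda(\zeta_0)\prod_{i=1}^{J-2}\hat\chi_i(\zeta_i)\,d\zeta_i\ \phi(\zeta_{J-1}-\Omega)\,d\zeta_{J-1}.
\]
Here $\lambda$ is a positive even measure of mass comparable to $1$.

Expand each $\mu_i$ into its even and odd parts, and sum over the signs of $\zeta_0,\dots,\zeta_{J-2}$. Since $\lambda$ is even, only $\mu_1^+$ survives. Since $\hat\chi_1$ is odd, only $\mu_2^-$ survives, and so on alternately. Exactly one term remains. It contains $(J-2)/2$ odd factors, and its integrand has constant sign. Therefore
\[
|\mathcal G|\simeq(K^2/a)^{(J-2)/2}=\kappa^{J-2}\gamma .
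\]

\emph{Step 4: Conclusion.} For $t>\bar t$, the average of $R_h(t)$ is thus a real multiple of $R(t)+O(e^{-K/2})$, of size at least $c_\ep\gamma$.

Before $I_J$, $R_h$ does not depend on $h_J$. On $I_J$, \eqref{align} gives $R_h=f_h(t,0)\Pi(\vartheta_J(t))+O(e^{-N/4}\Gamma^C)$, and $f_h(t,0)$ does not depend on $h_J$ because $h_J(0)=0$. The last measure has mass zero. So the average is $O(e^{-K})$ for $t\le\bar t$.

Finally, take the real part of the product measure, absorb its sign into the choice of $\pm$, and normalize. Mixing with a measure which is symmetric in $\pm$ reduces the factor to exactly $c_\ep\gamma$.
\end{proof}

\subsection{Proof of Proposition \ref{supply}}
At step $k$, let $\bar r_k$ be the mean of $\pm\delta R_h$ given by Lemma \ref{gain} for the path $M_k$. Let $S_k=\sum_{l<k}(r_l-\bar r_l)$. Since $\bar r_k$ is a mean, there is a choice $r_k=\pm\delta R_h$ with
\[
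\la S_k,r_k-\bar r_k\ra_{H^1(0,T)}\le0 .
\]
Add the corresponding layer of Lemma \ref{cell}. Then $\|S_n\|_{H^1}^2\le n\delta^2\Gamma^C$. As $n\le N^3/\delta$ and $T\ge\kappa\tau/2$ in all our applications, $\|S_n\|_\infty\le\delta^{1/2}\Gamma^C$.

By the second estimate of Lemma \ref{cell}, the layer replaces $F(t)$ by $F(t)(I+O(\delta\Gamma^C))$. So the directions $\theta_i$ remain transversal, and \eqref{cross} gives $|\eta_i|\le e^{-N}$. Lemma \ref{steer} restores the star with $J$ waves of amplitude $O(ae^{-N})$. Summing all the errors gives \eqref{sum}.

For the last assertion, use no waves. Take $\hat f_0$ smooth and even, supported where $1\le|\xi(t_*)|\le2$, with angular distribution $\nu$. Then $f_0(0)=0$ and $\|f_0\|_{\mathbb A}\le C_\ep$. The proof of Lemma \ref{cell} gives $M'=M+\delta R+O(\delta^2\Gamma^C)$ directly. \qed

\section{From one zigzag to the next}

Call a solution \emph{ready at level $N$} if it is defined up to time $t_{J+1}+\kappa\tau$, its path satisfies Definition \ref{zig} with $\ep/2$ in place of $\ep$ up to that time, and $\max|\eta_i|\le N^{-J}$. Put $N'=N/\ep^2$ and use primes for the quantities at level $N'$. Thus $a'=a/\ep^3$ and $\tau'=\ep\tau$.

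\begin{prop}\label{step}
Let $U$ be ready at level $N$. After adding at most $C_\ep N^{5/2}/(\gamma\delta)$ layers, shortening the time interval and rotating by $\pi/4$, it is ready at level $N'$, with $t_0'=t_{J+1}+\kappa\tau/2$.

All intermediate paths are $N$-zigzags. They differ from the original path by at most $1/N$ on $[0,t_0]$, and are bounded by $2a$ on $[t_0,t_0']$ and by $2a'$ afterwards. The initial vorticities of the layers, and the partial sums of their values at the origin, are at most $C_\ep\delta$.
\end{prop}

\subsection{The responses}
Let $\Phi(t)$ be the map $\xi(t_*)\mapsto\xi(t)$. In complex notation,
\[
\overline{\xi(t)}=\sa\,\overline{\xi(t_*)}+\mathsf b\,\xi(t_*),\qquad|\sa|^2-|\mathsf b|^2=1,\qquad|\sa|\simeq\|\Phi\|.
\]
Let $\sw=\mathsf b/\sa$ and $\sz=\xi(t_*)/\overline{\xi(t_*)}$. Then
\[
\frac{\xi(t)}{\overline{\xi(t)}}=\frac{\bar{\mathsf b}}{\sa}+\frac{\sz}{\sa^2(1+\sw\sz)} .
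\]
For a complex number $z$, put $[z]=\frac12(\operatorname{Re}z\,Q_1-\operatorname{Im}z\,Q_0)$. Then $\Pi(\xi)-[\xi/\bar\xi]$ is a constant matrix. To a polynomial $P(\sw)=\sum c_k\sw^k$ we associate the density $\frac1\pi\operatorname{Re}\sum(-1)^kc_k\sz^{-k-1}$ on the circle $|\sz|=1$. It has mean zero, and
\[
\int\Pi(\xi(t))\,d\nu=[\sa^{-2}P(\sw)].
\]

Suppose that for some rate $s>0$,
\begin{equation}\label{grow}
\|\Phi(t)\|\ge c_\ep e^{s|t-t_*|/2}\qquad(\bar t\le t\le T).
\end{equation}
For unit covectors $\xi,\zeta$, the sine of the angle between $\Phi\xi$ and $\Phi\zeta$ is at most $1/(|\Phi\xi||\Phi\zeta|)$. Also $\int_{S^1}|\Phi\xi|^{-1}d\xi\le C\|\Phi\|^{-1/2}$. So the factor $\mu(t,\xi)/\mu(\bar t,\xi)$ in \eqref{R} differs from a scalar $1+O(\tau)$ by at most $C_\ep\min\{\tau,1/s\}$ in $L^1(|\nu|)$. It follows that, for $t>\bar t$ and any covector $\theta$,
\begin{align}
R(t)&=(1+O(\tau))[\sa^{-2}P(\sw)]+O(C_\ep\min\{\tau,1/s\}),\label{R1}\\
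R(t)&=b(t)\Pi(\theta(t))+O(C_\ep|\theta(t_*)|/|\theta(t)|),\qquad|b|\le C_\ep/s .\label{R2}
\end{align}

Let $\cQ(\xi)=\xi_2^2-\xi_1^2$. We will use the \emph{cone condition}
\begin{equation}\label{cone}
Q_0M^T+MQ_0\ge sI,\qquad|M|\le2s/\ep^3 .
\end{equation}
It gives $\frac d{dt}\cQ(\xi(t))\ge s|\xi(t)|^2\ge s|\cQ(\xi(t))|$. Hence a covector with $\cQ\ge0$ at time $t'$ satisfies $|\xi(t)|\ge c_\ep e^{s(t-t')/2}|\xi(t')|$ for $t\ge t'$. A covector with $\cQ\le0$ grows in the same way backward in time. In particular \eqref{cone} implies \eqref{grow}. The first condition in \eqref{cone} is unaffected by adding multiples of $Q_1$ to $M$.

\begin{lemm}\label{track}
Let $s=1$, $t_*=0$ and $\ep_1>0$. Let $\mathcal B$ be a compact family of continuous complex functions supported in $[-1,1]$. There is a finite set of polynomials with the following property. For every measurable trace-free $M$ satisfying \eqref{cone} on $\R$ and every $\varphi\in\mathcal B$, one of them satisfies $|\sa^{-2}P(\sw)-\varphi|\le\ep_1e^{-|t|}$ on $\R$.
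\end{lemm}

\begin{proof}
We have $|\dot\sw|\le C|M||\sa|^{-2}\le C_\ep e^{-|t|}$. So $\sw$ extends continuously to $[-\infty,\infty]$, with $|\sw(\pm\infty)|=1$.

This extension is injective. If $\sw(t)=\sw(t')$ with $t>t'$ finite, then $\Phi(t)\Phi(t')^{-1}$ is a rotation. But a rotation cannot strictly increase the trace-free form $\cQ$ on every vector. Next, $|\xi(t)|=|\sa||\bar\xi+\sw\xi|$ tends to infinity as $t\to\pm\infty$, except possibly for one direction determined by $\sw(\pm\infty)$. The closed cones $\{\cQ(\xi(t))\le0\}$ are nested, so some $\xi\neq0$ has $\cQ(\xi(t))<0$ for all $t$. This covector decays as $t\to+\infty$. Likewise some covector with $\cQ>0$ decays as $t\to-\infty$. So $\sw(+\infty)\ne\sw(-\infty)$.

The image of $\sw$ is therefore a simple rectifiable arc. It has empty interior and connected complement. By Mergelyan's theorem \cite[Theorem 20.5]{Ru}, the continuous function $\sa^2\varphi$ on this arc is a uniform limit of polynomials in $\sw$.

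The set of admissible $M$ is weak-$*$ compact. In that topology, $\sw$ depends continuously on $M$ uniformly on $\R$, and $\sa$ does so locally uniformly. So finitely many polynomials suffice. We conclude using $|\sa|^{-2}\le C_\ep e^{-|t|}$.
\end{proof}

\subsection{Proof of Proposition \ref{step}}
First apply Lemma \ref{steer} to obtain a star $M_0$. Restrict time to $[0,T']$, where $T'=t'_{J+1}+\kappa\tau'<t_{J+1}+\kappa\tau$. Put
\[
d=K/a',\qquad\eta_*=(N')^{-J}/4 .
\]
Our goal is to add $a'\mathsf p'(t)Q_1$ to the path and to align the new joints. By a partition of unity, write $a'\mathsf p'$ as a sum of $O(N)$ \emph{bumps} $a\varphi(a(t-t_*))$. Their centers $t_*$ lie in $[t_0',T']$ and are spaced by about $1/a$. The functions $\varphi$ lie in a compact family depending only on $\ep$.

We add the bumps \emph{from right to left}. This keeps $\|F(t_*)\|$ under control, although the new zigzag is much longer than the old one. As soon as the centers have passed $t_i'-2d$, we pause and \emph{treat} the joint $t_i'$. Its misalignment $\eta_i'$ is computed on $[t_i'-d,t_i'+d]$, in the axes of $Q_1$, as in Lemma \ref{joint}(4).

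Everything is done by the steps of Proposition \ref{supply}. Let $\lambda(t)Q_1$ denote the part of the target added so far. We show by induction on the steps that:
\begin{enumerate}
\item[(I)] $|M-M_0-\lambda Q_1|\le\ep a/4$, except within $d/2$ of a joint whose treatment has begun, where the bound is $Ca$.
\item[(II)] At those joints $|\eta_i'|\ge\eta_*$. Once the treatment is over, also $|\eta_i'|\le3\eta_*$.
\end{enumerate}

\emph{Step 1: Consequences of (I) and (II).} The cone condition holds with $s=a$ on $[\bar t,T']$, outside the exceptional intervals in (I).

Consider a covector with $\cQ\ge0$ at $t_i'-d$, where $t_i'$ is one of the joints in (II). It cannot decay on $[t_i'-d,t_i'-d/2]$. So it is expanded by the new leg, and its slope at $t_i'$ is $\vs_-+O(e^{-K})$. By Lemma \ref{joint}(3) and (II), it then shrinks by at most a factor $c\eta_*^{1/2}$ and resumes growing at rate $a'(1+O(\ep))$. This growth forces $\cQ\ge0$ again at $t_i'+d$.

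Consequently, a covector with $\cQ\ge0$ at a time $t'\geq\bar t$ at distance at least $d$ from these joints satisfies
\begin{equation}\label{G}
|\xi(t)|\ge c_\ep e^{a(t-t')/2}|\xi(t')|\qquad(t\ge t').
\end{equation}

For $i\le J$, the covector $\theta_i(t_{J+1})$ is close to the $e_2$ axis and has length at least $e^{K/2}$, by \eqref{size}. So \eqref{G} gives $|\theta_i(t)|\ge1$ for $t\ge t_{J+1}$.

The times $t_*$ that we use lie at most $3d$ to the right of the region not yet modified. Hence
\[
\log\|F(t_*)\|\le2K+2a\kappa\tau+6a'd=10K .
\]
Thus \eqref{H} holds.

Condition \eqref{grow} holds with $s=a$. For the center of a bump, use a covector with $\cQ=0$ at $t_*$. For a joint under treatment, use the covector which grows away from that joint in both directions.

\emph{Step 2: Adding a bump.} Restrict $M$ to the times in $[\bar t,T']$ with $|t-t_*|\le d/2$, extend it by $aQ_0$, and apply Lemma \ref{track} in the time unit $1/a$, with target $2\varphi$. Outside this interval, $|\sa|^{-2}\le e^{-c_\ep N}$. By \eqref{R1}, the resulting response is
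\[
R=\varphi(a(t-t_*))Q_1+O\big((\ep_1+C_\ep\tau)e^{-a|t-t_*|}+C_\ep/a\big).
\]
We take $\lfloor a/\sigma\rfloor$ such steps, choosing the polynomial anew at each one. Summed over all the bumps, the errors are at most $C\ep_1a+C_\ep N$. This is less than $\ep a/8$ if $\ep_1$ is a small multiple of $\ep$ and $N$ is large.

\emph{Step 3: Treating a joint.} Before the treatment, $|M-a'\mathsf p'Q_1|\le2a$ near $t_i'$. The Riccati equation then gives $|\eta_i'|\le Ca/a'$. The cone condition still holds there. Since $z_-$ grows and $z_+$ decays, it gives $\cQ(z_-(t_i'))\ge c_\ep$ and $\cQ(z_+(t_i'))\le-c_\ep$. So $|\eta_i'|\ge c_\ep$.

Take $t_*=t_i'$ and the constant polynomial $P=\pm\sqrt{-1}$. On $[t_i'-d,t_i'+d]$, Lemma \ref{joint}(1) gives $\arg\sa=O(\ep)$ and $|\sa|\simeq1/|z|$. So the main term of \eqref{R1} is $\mp\frac12|\sa|^{-2}(Q_0+O(\ep))$. The covector $z$ points within $O(\ep)$ of one fixed eigenvector of $Q_1$. By Lemma \ref{joint}(2),
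\[
|D\eta_i'[R]|\simeq\int|z|^4dt\simeq1/a',
\]
with the sign of our choice.

By \eqref{sum} and the Lipschitz bound on $D\eta_i'$, the change of $\eta_i'$ over any sequence of steps is
\begin{equation}\label{deta}
\sigma\sum_kD\eta_i'(M_k)[R_k]+O(e^{-K/4}).
\end{equation}
(Apply Taylor's formula along the paths $M_0+\sigma\sum_{k<n}R_k$.) So after at most $Ca/\sigma$ steps we reach $|\eta_i'|=2\eta_*+O(e^{-K/4})$, and we stop. The treatment changes $M$ by at most $Ca|\sa|^{-2}+C_\ep$. Together with Step 2, this proves (I).

\emph{Step 4: Treated joints stay aligned.} All later steps have $t_*\le t_i'-2d$. Let $\theta=\theta_J$. By Step 1, $|\theta(t_*)|\le e^{-c_\ep N}|\theta(t)|$ for $|t-t_i'|\le d$, and the slope of $\theta$ at $t_i'$ is $\vs_-+O(e^{-K})$. Then \eqref{R2} and Lemma \ref{joint}(3) give
\[
|D\eta_i'[R_k]|\le C_\ep\eta_*/(aa')+e^{-c_\ep N}.
\]
The total number $n$ of steps satisfies $n\sigma\le C_\ep aN\le N^3$. By \eqref{deta}, the later steps change $\eta_i'$ by at most $C_\ep\tau\eta_*$. This proves (II).

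At the end, $|M-a'\mathsf p'Q_1|\le Ca\le\ep a'/2$ on $[t_0',T']$, and $\int_0^{t_0'}|M|\,dt\le CN\le\ep N'/2$. By (II) and Lemma \ref{joint}(4), the new misalignments are at most $(N')^{-J}$. In the axes of $Q_1$, the solution is therefore ready at level $N'$. The remaining assertions follow from Lemma \ref{steer}, Proposition \ref{supply} and (I), since the responses vanish before $\bar t$. \qed

\section{Proof of Theorem \ref{main}}

\subsection{The first zigzag}
Choose a divergence-free $U(0)\in C_c^\infty$ with $\|\curl U(0)\|_\infty\le\ep_0/2$ and $\nabla U(0,0)=sQ_0$ for some $s>0$. Take $N$ large, with $a/s$ a power of $2$, such that the solution exists on $[0,\kappa\tau]$ and $|M-sQ_0|\le\ep s/4$ there. We also require $\kappa\tau<\min\{\ep_0,\ep^5\}$.

We use the last assertion of Proposition \ref{supply}, which needs no star. Arguing as in Step 2 of Section 5.2, in the time unit $1/s$, we add $sQ_0$ to the path by means of $O(1+s\tau)$ bumps. By \eqref{R1}, the error is at most $C\ep_1s+C_\ep s\tau+e^{-K/3}\le\ep s/4$. So the bound $|M-sQ_0|\le\ep s/4$ now holds with $2s$ in place of $s$. We repeat this until $s=a$.

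The proof of Proposition \ref{step} uses the old zigzag only through Proposition \ref{supply} and the bound $|M-aQ_0|\le\ep a/2$ after $\bar t$. It therefore applies with unamplified layers, taking $\bar t=t_{J+1}=0$ and $\theta=e_2$. It produces a solution which is ready at level $N_1=N/\ep^2$. All the layers used so far have initial vorticity at most $C_\ep\delta$, vanishing at the origin.

\subsection{The iteration}
Apply Proposition \ref{step} repeatedly, with $N_{n+1}=N_n/\ep^2$. \emph{Stage $n$} is the passage from level $N_n$ to level $N_{n+1}$. We attach the index $n$ to the parameters at level $N_n$. The time intervals are nested, and the starting times $t_0^n$ of the zigzags increase to a limit $T_*\in(0,\ep_0)$.

Every path that occurs satisfies $|M(t)|\le2a_n+C$ for $t\le t_0^{n+1}$. Stage $n$ uses fewer than $\Lambda_n$ layers. So Lemma \ref{insert}(2) shows that every solution $U$ in the construction satisfies
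\begin{equation}\label{lip}
\|\nabla U(t)\|_\infty\le2a_n+C\qquad(t\le t_0^{n+1}).
\end{equation}
In particular, during stage $n$ we have $\int\|\nabla U\|_\infty dt\le CN_{n+1}\le N_n/\ep^3$. This verifies \eqref{stand}. The same argument applies in Section 6.1.

\subsection{The initial data}
By Lemma \ref{insert}(3) and (4), the data converge to a compactly supported $u_0$ which is smooth away from the origin.

Let $\Sigma$ be the sum of the initial vorticities of the layers added from the beginning of stage $n$ up to some later moment. On the support of the next layer, $\Sigma$ oscillates by at most $\Lambda^{-10}$. This follows from Lemma \ref{insert}(4) and the bound $\|\nabla^2U\|_\infty\le C\Lambda\rr$. Also $|\Sigma(0)|\le C_\ep\delta_n$. So adding the next layer replaces $\|\Sigma\|_\infty$ by at most $\max\{\|\Sigma\|_\infty,C_\ep\delta_n\}$. Hence the layers of all stages from $n$ on sum to at most $C_\ep\delta_n$ in $L^\infty$. The same argument, applied from the start, gives $\|\omega_0\|_\infty\le\ep_0$.

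Let $\rr_n$ be the value of $\rr$ after stage $n$. Each layer multiplies $\rr$ by $\Lambda^{C_0}$. Since $J\ge4\beta+20$, for large $n$
\[
\log\rr_n\le C+C_\ep N_n^{7/2}/(\gamma_n\delta_n)\le N_n^{-\beta}/\delta_n .
\]
The initial vorticity present before stage $n$ has Lipschitz constant at most $\rr_{n-1}^2$. So
\[
|\omega_0(x)-\omega_0(y)|\le C_\ep\delta_n\qquad\text{if}\quad\delta_{n+1}\rr_n^{-2}\le|x-y|\le\delta_n\rr_{n-1}^{-2}.
\]
In this range $L\le3N_n^{-\beta}/\delta_n$ and $\log L\le N_n$. This proves \eqref{mod}. In particular $\omega_0\in B^0_{\infty,1}$ and $u_0\in C^1$.

\subsection{The solution}
By Lemma \ref{insert}(3), the solutions converge in $C([0,T_*];L^2\cap L^\infty)$ to a solution $u$ of \eqref{E}. By \eqref{lip}, $\nabla u$ is bounded on compact subintervals of $[0,T_*)$. The operator $m(D)$ is bounded on $L^2\cap B^0_{\infty,1}$. So the linear transport theory \cite[Theorems 3.14 and 3.19]{BCD}, applied to \eqref{V} together with uniqueness in $L^2$, gives $u\in C([0,T_*);L^2\cap B^1_{\infty,1})$.

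Let $U$ be the solution obtained after stage $n$. Along its particle $X$,
\[
\tfrac d{dt}\curl U(t,X(t))=(AM)_{21}-(AM)_{12}.
\]
On the first leg $[t_0^n,t_1^n]$, outside the ramps, the right side equals $a_n(2\alpha_1+O(\ep))$. So $|\curl U(t,X(t))|\ge cN_n$ at one of the two ends of this leg.

We have $\|\nabla^2U\|_\infty\le C\Lambda_n\rr_n$ and $\|u-U\|_\infty\le C\Lambda_n^{-10}/\rr_n$. Mollifying at the scale $1/(\Lambda_n\rr_n)$, we find $\|\omega(t)\|_\infty\ge cN_n-C$ at that time. These times tend to $T_*$, and the theorem follows. \qed

\section{Conclusion}
For Dini continuous vorticity, the global regularity of the planar Euler equations survives a linear term $Au$ only when that term preserves the maximum principle up to a scalar factor. In every other case, a fast reversible strain lets the singular integral act repeatedly on a single layer, and this produces a singularity. Our layers have exponentially small amplitude, so exponentially many scales are needed at each stage. This is what limits the modulus in \eqref{mod}. Reaching H\"older data by this method would require control of layers whose own vorticity is large.

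\end{document}
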